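\documentclass[12pt,reqno]{amsart}
\usepackage{amsfonts,amssymb,amsmath}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\mmod}[1]{\,\,(\text{mod}\,\,#1)}
\def\calA{{\mathcal A}}\def\calB{{\mathcal B}}\def\calD{{\mathcal D}}
\def\calI{{\mathcal I}}\def\calP{{\mathcal P}}\def\calQ{{\mathcal Q}}
\def\calZ{{\mathcal Z}}\def\grS{{\mathfrak S}}
\def\dbR{{\mathbb R}}\def\dbZ{{\mathbb Z}}\def\dbC{{\mathbb C}}
\def\eps{\varepsilon}\def\le{\leqslant}\def\ge{\geqslant}
\def\d{{\,{\rm d}}}\def\card{{\rm card}}

\begin{document}
\title[Three squares and restricted digits]{On Linnik's problem for thin sets:\\ sums of three squares and restricted digits}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract} We show that every large squarefree integer $n$ not congruent to $7$ modulo $8$ has a representation $n=x_1^2+x_2^2+x_3^2$ in which a positive proportion of the digits of $x_3$ are prescribed, in any positions other than the last. In a large base one may instead forbid a digit altogether. Both conclusions come from a measure on the possible values of $x_3$ whose Fourier transform we evaluate, with a power saving, at every real frequency.\end{abstract}
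\maketitle

\section{Introduction} We call an integer $n>1$ {\it eligible} when it is squarefree and $n\not\equiv 7\mmod{8}$. By the work of Gauss and Siegel, the number $r_3(n)$ of integral solutions of
\begin{equation}\label{1.1}
n=x_1^2+x_2^2+x_3^2
\end{equation}
is then $n^{1/2+o(1)}$. It is natural to ask whether $x_3$ may be confined to a thin set. Linnik \cite{Lin1968} conjectured for large odd eligible $n$ that the interval $[0,n^\eps]$ suffices. Wooley \cite{Woo2014} proved this for almost all $n$, with $x_3\le (\log n)^{1+\eps}$, and Sun and Zhao \cite{SZ2026} have since found the correct scale $\sqrt{\log n}$.

Far less is known if no exceptional $n$ are allowed. Golubeva and Fomenko \cite{GF1990} obtained $|x_3|\le n^{1/2-\delta}$ for some $\delta>0$, and Humphries and Radziwi\l\l\ \cite{HR2022} reached $|x_3|\le n^{4/9+\eps}$ when $n\equiv 3\mmod{8}$. These results, like those for almost primes \cite{BB2005} and smooth numbers \cite{BBD2009}, descend from the equidistribution theorem of Duke \cite{Duk1988} and Iwaniec \cite{Iwa1987}. They control the approximate size of $x_3$, or its residue to a small modulus. In other words, they reach its leading digits or its final ones.

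The digits in between present a different problem. Write $N=\sqrt n$. To control a central digit of $x_3$, one needs cancellation in $e(ax_3/q)$ with $q$ of size about $N^{1/2}$. The sphere modulo $q$ then has about as many points as (\ref{1.1}) has solutions, so equidistribution modulo $q$ cannot be expected to help. Our purpose is to overcome this difficulty.

Some local condition is needed. We say that an integer $z$ is {\it admissible for $b$} when $n-z^2$ and $b$ have no odd prime factor in common, and in addition, if $b$ is even, the integer $z$ is even precisely when $n\equiv 1\mmod{4}$. This depends only on the residues of $z$ modulo the primes dividing $b$. The number of admissible classes modulo $b$ is at least
\begin{equation}\label{1.2}
\tfrac12 b\prod_{p|b,\ p>2}(1-2/p).
\end{equation}
Denote by $R(n;\calA)$ the number of integral solutions of (\ref{1.1}) with $x_3\in \calA$, and put $\eta=10^{-6}$.

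\begin{theorem}\label{theorem1.1}
There is a number $b_0$ with the following property. Let $b\ge b_0$, let $n$ be eligible and large in terms of $b$, and suppose that $N/(2b)<b^k\le bN$. Let $\calD_0,\ldots ,\calD_{k-1}$ be non-empty subsets of $\{0,1,\ldots ,b-1\}$ for which the set
$$\calA=\{ d_0+d_1b+\ldots +d_{k-1}b^{k-1}:d_i\in \calD_i\}$$
lies in $[0,N/2]$. Suppose that $\calD_0$ contains a digit admissible for $b$, and that $\card(\calD_i)\ge b-b^\eta$ for all but at most $\eta k$ indices $i$. Then
$$R(n;\calA)\gg_b r_3(n)N^{-1}\card(\calA).$$
\end{theorem}

This lower bound has the expected order of magnitude. We record two special cases.

\begin{corollary}\label{corollary1.2}
For each base $g\ge 2$ there is a number $c>0$ with the following property. Let $n$ be eligible and large, and let $K$ be the largest integer with $g^K\le N/2$. Choose any set $\calI\subseteq \{1,\ldots ,K-1\}$ with $\card(\calI)\le cK$, and any digits $e_i$ $(i\in \calI)$. Then (\ref{1.1}) has a solution with $0\le x_3<g^K$ in which, for each $i\in \calI$, the coefficient of $g^i$ in the base $g$ expansion of $x_3$ is $e_i$.
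\end{corollary}

\begin{corollary}\label{corollary1.3}
Let $b$ be a sufficiently large base, and let $\calB$ be a set of at most $b^\eta$ digits. Then for every large eligible $n$, the equation (\ref{1.1}) has a solution in which $x_3$ is positive and has no base $b$ digit in $\calB$.
\end{corollary}

The last digit must be left free in Corollary \ref{corollary1.2}, since $x_3$ is odd whenever $n\equiv 3\mmod{8}$. For primes, results of these two types are due to Bourgain \cite{Bou2015} and Maynard \cite{May2019}. Green \cite{Gre2025} has treated Waring's problem with restricted digits when there are many variables.

Underlying Theorem \ref{theorem1.1} is the asymptotic formula of Theorem \ref{theorem2.2} below, which has nothing to do with digits. It yields the following analogue of Weyl's inequality.

\begin{theorem}\label{theorem1.4}
For every large eligible $n$, there is a probability measure $\mu$ on $\dbZ$, with $\mu(z)\ll R(n;\{z\})/r_3(n)$, such that uniformly for $\alpha\in \dbR$ one has
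$$\sum_z\mu(z)e(\alpha z)\ll N^{-3\eta}+\max_{1\le q\le N^{1/100}}\frac{q^\eps}{q+N\|2q\alpha\|}.$$
\end{theorem}

\begin{corollary}\label{corollary1.5}
Let $\alpha$ be a real algebraic irrational. Then for every large eligible $n$ and every real $\beta$, the equation (\ref{1.1}) has a solution with $\|\alpha x_3-\beta\|<n^{-\eta}$.
\end{corollary}

For four or more squares, the circle method gives power savings uniformly in the frequency (see \cite{Mag2007}). We know of no earlier estimate of this strength for three squares. We stress that we restrict only one variable, and that we neither prove Linnik's conjecture nor improve the exponent $4/9$ for intervals.

The proof begins by writing the number of representations of $n-z^2$ as a sum of two squares in terms of divisors $d\le N$. When $d$ is close to $N$, a progression $z=\nu+dj$ has boundedly many terms in range, and no cancellation is visible. We therefore count only those $z$ for which $n-z^2$ has a prime factor $p\equiv 1\mmod{4}$ whose size is a small power of $N$. This reduces the range of $d$ to $N/\sqrt p$, and the progressions acquire some length. Along each progression we take the supremum over all frequencies, and bound it by a fourth moment. The frequency has now disappeared. What remains concerns roots of quadratic congruences at a coarse scale, and is settled by a theorem of Duke, Friedlander and Iwaniec \cite{DFI2012}.

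The use of such roots in divisor problems goes back to Hooley \cite{Hoo1963}. The idea of combining their equidistribution with a small factor of the modulus is due to Iwaniec \cite{Iwa1978} (see also \cite{DFI1995}). The Fourier analysis of digits in \S5 follows Dartyge and Mauduit \cite{DM2000}, as well as \cite{Bou2015} and \cite{May2019}. To ensure that suitable primes $p$ exist for every $n$, we appeal to the zero-free half-plane established in the recent preprint \cite{OAI2026}. That result enters only through Lemma \ref{lemma2.1}, and Theorem \ref{theorem2.2} is independent of it.

Throughout, $p$ denotes a prime, $e(\theta)=e^{2\pi i\theta}$, and $\|\theta\|$ is the distance from $\theta$ to $\dbZ$. An estimate containing $\eps$ is claimed for every $\eps>0$, with an implicit constant that may depend on $\eps$. A starred sum runs over reduced residues.

\section{Opening manoeuvres} In this section we construct our weight and state the formula from which everything else is derived. Let $n$ be large and eligible, and put
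$$W=N^{1/26000}\quad \text{and}\quad Q=N^{1/100}.$$
Write $\chi$ for the non-principal character modulo $4$, and $\psi$ for the Kronecker symbol $(-4n/\cdot)$. The theorems of Gauss, Dirichlet and Siegel give
\begin{equation}\label{2.1}
r_3(n)\asymp NL(1,\psi)\quad \text{and}\quad L(1,\psi)\gg N^{-\eps}.
\end{equation}
Let $\calP$ be the set of primes $p$ with $W<p\le W^2$, $p\equiv 1\mmod{4}$ and $(n/p)=1$, and put $\Lambda=\sum_{p\in \calP}1/p$. Plainly $\Lambda\ll 1$.

\begin{lemma}\label{lemma2.1} One has $\Lambda=\frac14\log 2+o(1)$ as $n\rightarrow \infty$.
\end{lemma}

\begin{proof} The main theorem of \cite{OAI2026} asserts that no Dirichlet $L$-function vanishes in the half-plane $\text{Re}(s)>7/8$. By the explicit formula, every non-principal character $\xi$ modulo $4n$ therefore satisfies
$$\sum_{p\le x}\xi(p)\log p\ll x^{7/8}(\log nx)^2,$$
whence $\sum_{W<p\le W^2}\xi(p)/p=o(1)$. When $p\nmid 2n$, the congruence conditions defining $\calP$ are detected by $\frac14(1+\chi(p)+(4n/p)+\psi(p))$. Only $O(1)$ primes exceeding $W$ divide $n$, and so the lemma follows from Mertens' theorem.
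\end{proof}

Fix an even natural number $M$, on which implicit constants may depend. Let $\calZ$ be the set of integers in $[0,N/2]$ admissible for $M$. Put $\lambda=2$ when $n\equiv 3\mmod{8}$, and $\lambda=1$ otherwise, and write
$$m=m(z)=(n-z^2)/\lambda .$$
On examining the cases $n\equiv 1,2\mmod{4}$ and $n\equiv 3\mmod{8}$, one finds that for $z\in \calZ$ the number $m$ is an integer with $m\equiv 1\mmod{4}$ and $(m,M)=1$.

Let $r(l)=\sum_{d|l}\chi(d)$, so that $R(n;\{z\})=4r(m)$. Our weight is
$$\omega(z)=\sum_{\substack{p\in \calP\\ p|m}}r(m/p)\quad (z\in \calZ).$$
The sum has $O(1)$ terms, and $r(m/p)\le r(m)$ because $p\equiv 1\mmod{4}$. Thus
\begin{equation}\label{2.2}
0\le \omega(z)\ll R(n;\{z\}).
\end{equation}

The main term involves the function
$$G(s)=\frac{L(s,\chi)L(s,\psi)}{\zeta(2s)}\prod_{p|M}\frac{(1-\chi(p)p^{-s})(1-\psi(p)p^{-s})}{1-p^{-2s}}.$$
We put $\grS=G(1)$, so that by (\ref{2.1}) one has
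\begin{equation}\label{2.3}
\grS\asymp r_3(n)/N\quad \text{and}\quad \grS\gg N^{-\eps}.
\end{equation}
When $(q,M)=1$, define
$$A(q,a)=\frac{\chi(q)}{q}\prod_{p|q}\Bigl( 1+\frac{\chi(p)}{p}\Bigr)^{-1}\sum_{\substack{0\le \nu<q\\ q|\nu^2-n}}e(-a\nu/q),$$
and otherwise put $A(q,a)=0$. Since $n$ is squarefree, we have $A(q,a)\ll q^{\eps-1}$. Also $A(1,a)=1$.

\begin{theorem}\label{theorem2.2} Let $f:\dbZ\rightarrow \dbC$ be supported on $\calZ$, and write $\widehat f(\theta)=\sum_zf(z)e(\theta z)$. Then
$$\sum_{z\in \calZ}f(z)\omega(z)=4\Lambda \grS\sum_{q\le Q}\,\sideset{}{^*}\sum_{a\bmod q}A(q,a)\widehat f(a/q)+O\Bigl( N^{1-4\eta}\int_0^1|\widehat f(\theta)|\d\theta \Bigr) .$$
\end{theorem}

We prove this in \S\S3 and 4. We twice use the familiar fact that when points $\theta_i$ are spaced at least $\delta$ apart modulo $1$, then
\begin{equation}\label{2.4}
\sum_i\min \{ H,\|\alpha+\theta_i\|^{-1}\} \ll H+\delta^{-1}\log (2/\delta).
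\end{equation}

\section{Roots of quadratic congruences}
Our object here is to show that, within the progressions on which $d$ divides $n-z^2$, divisibility by primes of $\calP$ does not correlate with any additive character. Put $\kappa=1$ when $n\equiv 1\mmod{4}$, and $\kappa=2$ otherwise, so that $\Delta=\kappa^2n$ is a fundamental discriminant. By a {\it root modulo $d$} we mean an integer $\nu$ with $0\le \nu<d$ and $d|\nu^2-\Delta$. The number $\rho(d)$ of roots is multiplicative, and $\rho(d)\ll d^\eps$. Write
$$T_h(d)=\sum_\nu e(h\nu/d),$$
where here and in the rest of this section $\nu$ runs over the roots modulo $d$.

\begin{lemma}\label{lemma3.1} Let $h$ and $l$ be natural numbers, and let $Y\ge 1$. Suppose that $\Psi$ is smooth and supported on $[Y,2Y]$, with $|\Psi(y)|\le 1$ and $y^2|\Psi''(y)|\le 1$. Then
$$\sum_{c\equiv 0\mmod{l}}\Psi(c)T_h(c)\ll h^{1/4}(Y+h\sqrt\Delta)^{3/4}\Delta^{1/8-1/1332}.$$
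\end{lemma}

\begin{proof} See \cite[Theorem 1.1]{DFI2012}.\end{proof}

Fix a smooth function $F\ge 0$, supported on $[1,2]$, with $F\ge 1$ on $[\frac54,\frac74]$. Let $W\le P\le W^2$, and put $\calQ=\calP\cap (P,2P]$. For $p\in \calQ$, define
$$\gamma_p(u)=\begin{cases}1-2/p,&\text{when $p|u^2-\Delta$,}\\ -2/p,&\text{otherwise.}\end{cases}$$
Since $\rho(p)=2$, this function has mean value zero modulo $p$.

\begin{lemma}\label{lemma3.2} Let $q$ be a product of four distinct primes from $\calQ$, let $j\in \dbZ$, and suppose that $1\le D\le N$. Then
$$\sum_{(d,q)=1}F(d/D)\sum_\nu \prod_{p|q}\gamma_p(\nu+dj)\ll P^3N^{1-1/1332+\eps}.$$
\end{lemma}

\begin{proof} On expanding the product, we find that the left hand side equals
\begin{equation}\label{3.1}
\sum_{t|q}\Xi(t)\prod_{p|(q/t)}(-2/p),
\end{equation}
where
$$\Xi(t)=\sum_{(d,q)=1}F(d/D)\,\card \{ u\in [dj,dj+d)\cap \dbZ:td|u^2-\Delta\} .$$
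The inner count is that of the roots $u$ modulo $td$ for which $u/(td)$ lies in $[j/t,(j+1)/t)$ modulo $1$. This interval does not depend on $d$. Hence the Erd\H os--Tur\'an inequality shows, for $H\ge 1$, that
$$\Xi(t)-\frac1t\sum_{(d,q)=1}F(d/D)\rho(td)\ll \frac{N^{1+\eps}}{H}+\sum_{h\le H}\frac1h\Bigl| \sum_{(d,q)=1}F(d/D)T_h(td)\Bigr| .$$
By M\"obius inversion, the last inner sum is a signed sum of the $16$ expressions
$$\sum_{c\equiv 0\mmod{tv}}F(c/(tD))T_h(c)\quad (v|q).$$
Since $tD\ll P^4N$, Lemma \ref{lemma3.1} shows each of these to be $O(hP^3N^{1-1/666})$. We take $H=N^{1/1332}$, and obtain
$$\Xi(t)=\prod_{p|t}(2/p)\sum_{(d,q)=1}F(d/D)\rho(d)+O(P^3N^{1-1/1332+\eps}).$$
The main terms cancel on substitution into (\ref{3.1}), and the lemma follows.
\end{proof}

The next estimate is the heart of the argument.

\begin{lemma}\label{lemma3.3} Suppose that $|\beta_p|\le 1$ for $p\in \calQ$. Then for every $\alpha\in \dbR$ and every interval $I\subseteq [0,N]$, one has
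$$\sum_{d\le 2N/\sqrt P}\Bigl| \sum_{\substack{u\in I\\ d|u^2-\Delta}}e(\alpha u)\sum_{\substack{p\in \calQ\\ p\nmid d}}\beta_p\gamma_p(u)\Bigr| \ll N^{1+\eps}P^{-1/8}.$$
\end{lemma}

\begin{proof} Given a root $\nu$ modulo $d$, put
$$g_{d,\nu}(j)=\sum_{\substack{p\in \calQ\\ p\nmid d}}\beta_p\gamma_p(\nu+dj)\quad \text{and}\quad U(d,\nu)=\sup_{\theta,I'}\Bigl| \sum_{j\in I'}g_{d,\nu}(j)e(\theta j)\Bigr| ,$$
the supremum being over real $\theta$ and intervals $I'\subseteq [0,N/d]$. On writing $u=\nu+dj$, we see that it suffices to bound $\sum_d\sum_\nu U(d,\nu)$.

Suppose first that $d\le NP^{-2}$. When $p\nmid d$, the function $\gamma_p(\nu+dj)$ is a linear combination of the $e(hj/p)$ with $1\le h<p$, the coefficients having modulus at most $2/p$. The fractions $h/p$ are spaced at least $(2P)^{-2}$ apart, so (\ref{2.4}) gives
$$U(d,\nu)\ll P^{-1}(N/d+P^2\log P)\ll N^{1+\eps}(dP)^{-1}.$$
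These values of $d$ therefore contribute $O(N^{1+\eps}P^{-1})$.

The remaining values are covered by $O(\log N)$ intervals $[\frac54D,\frac74D]$, in each of which $J=N/D$ satisfies $\frac12\sqrt P\le J\le 2P^2$. Fix one such $D$. For $D\le d\le 2D$, write
$$S_{d,\nu}(\theta)=\sum_{0\le j\le J}g_{d,\nu}(j)e(\theta j).$$
The sum defining $U(d,\nu)$ is the convolution of $S_{d,\nu}$ with $\sum_{j\in I'}e(\theta j)$. The latter function has $L^{4/3}$-norm $O(J^{1/4})$, and so H\"older's inequality yields
\begin{equation}\label{3.2}
U(d,\nu)^4\ll J\int_0^1|S_{d,\nu}(\theta)|^4\d\theta .
\end{equation}
By orthogonality, the integral here is equal to
\begin{equation}\label{3.3}
\sum_{\substack{0\le j_1,\ldots ,j_4\le J\\ j_1+j_2=j_3+j_4}}\ \sum_{\substack{p_1,\ldots ,p_4\in \calQ\\ (p_1p_2p_3p_4,d)=1}}\beta_{p_1}\beta_{p_2}\overline{\beta_{p_3}\beta_{p_4}}\prod_{i=1}^4\gamma_{p_i}(\nu+dj_i).
\end{equation}

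Consider the terms with $p_a=p_b$, for a given pair $a\ne b$. The integers $(\nu+dj)^2-\Delta$ are non-zero and $O(N^2)$, so each has $O(1)$ prime factors in $\calQ$. Hence
$$\sum_{p\in \calQ}|\gamma_p(\nu+dj)|\ll 1,\quad \text{whilst}\quad \sum_{0\le j\le J}|\gamma_p(\nu+dj)|\ll 1+J/P\quad (p\nmid d).$$
The first bound disposes of the sums over the other two primes, and for given $j_a$ and $j_b$ there are $O(J)$ choices for the other two variables $j_i$. The terms in question thus contribute
$$\ll J\sum_{j_a}\sum_{p\nmid d}|\gamma_p(\nu+dj_a)|\sum_{j_b}|\gamma_p(\nu+dj_b)|\ll J^2(1+J/P)\ll J^3P^{-1/2}.$$

When the $p_i$ are distinct, choose $j$ with $j\equiv j_i\mmod{p_i}$ for $1\le i\le 4$. This choice is independent of $d$ and $\nu$, and $\gamma_{p_i}(\nu+dj_i)=\gamma_{p_i}(\nu+dj)$. We may therefore apply Lemma \ref{lemma3.2} to each of the $O(J^3P^4)$ such terms of (\ref{3.3}). In view of (\ref{3.2}), we deduce that
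$$\sum_dF(d/D)\sum_\nu U(d,\nu)^4\ll N^\eps J^4(DP^{-1/2}+P^7N^{1-1/1332}).$$
Now $N\le 2DP^2$ and $P^{19/2}\le N^{19/26000}\le N^{1/1332}$, so the right hand side is $O(N^\eps J^4DP^{-1/2})$. A second application of H\"older's inequality gives
$$\sum_dF(d/D)\sum_\nu U(d,\nu)\ll N^\eps D^{3/4}(J^4DP^{-1/2})^{1/4}=N^{1+\eps}P^{-1/8}.$$
The lemma follows on summing over $D$.
\end{proof}

\section{The Fourier transform of the weight}
We now prove Theorem \ref{theorem2.2}. For a function $E$ on the integers of $[0,N/2]$, write
$$\|E\|_*=\sup_{\alpha\in \dbR}\Bigl| \sum_{0\le z\le N/2}E(z)e(\alpha z)\Bigr| .$$
Fix a smooth non-increasing function $w$ on $(0,\infty)$ which vanishes on $[2,\infty)$ and satisfies $w(x)+w(1/x)=1$. Its Mellin transform is
$$\widetilde w(s)=-s^{-1}\int_0^\infty w'(x)x^s\d x.$$
This has a single pole, at $s=0$ and with residue $1$, and decays rapidly in vertical strips.

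When $l\equiv 1\mmod{4}$ and $d|l$, one has $\chi(d)=\chi(l/d)$. Pairing $d$ with $l/d$, we obtain
$$r(l)=2\sum_{d|l}\chi(d)w(d/\sqrt l).$$
Put $Z=Z(z,p)=\sqrt{m(z)/p}$, and for all integers $z\in [0,N/2]$ define
$$\omega_0(z)=2\sum_{p\in \calP}\sum_{\substack{(d,M)=1\\ pd|n-z^2}}\chi(d)w(d/Z),\qquad \omega_1(z)=2\sum_{p\in \calP}\frac2p\sum_{\substack{(d,M)=1\\ d|n-z^2}}\chi(d)w(d/Z).$$
Then $\omega=\omega_0$ on $\calZ$. In both sums, only terms with $d\le 2N/\sqrt p$ occur.

\begin{lemma}\label{lemma4.1} One has $\|\omega_0-\omega_1\|_*\ll N^{1+\eps}W^{-1/8}$.
\end{lemma}

\begin{proof} It suffices to treat the primes in one dyadic block $\calQ=\calP\cap (P,2P]$, with $d$ restricted to $d\le 2N/\sqrt P$. For $p\in \calQ$ and $i\in \{1,2\}$, there are $O(Np^{-i})$ values of $z$ with $p^i|n-z^2$. By the divisor bound, the terms with $p|d$ therefore contribute $O(N^{1+\eps}P^{-1})$.

Since $d$ and $p$ are odd, the other terms contribute
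$$2\sum_{\substack{d\le 2N/\sqrt P\\ (d,M)=1}}\chi(d)\sum_{\substack{0\le z\le N/2\\ d|(\kappa z)^2-\Delta}}e(\alpha z)\sum_{\substack{p\in \calQ\\ p\nmid d}}\gamma_p(\kappa z)w(d/Z).$$
We separate the variables by means of the formula
$$w(d/Z)=\frac1{2\pi i}\int_{(1/\log n)}\widetilde w(s)d^{-s}p^{-s/2}m(z)^{s/2}\d s.$$
The factor $m(z)^{s/2}$ is bounded and has total variation $O(1+|s|)$, so it may be removed by partial summation. Next put $u=\kappa z$, and note that $\kappa^{-1}\sum_{0\le t<\kappa}e((\alpha+t)u/\kappa)$ equals $e(\alpha u/\kappa)$ when $\kappa|u$, and vanishes otherwise. Lemma \ref{lemma3.3} now applies with $\beta_p=p^{-s/2}$. The integral of $(1+|s|)|\widetilde w(s)|$ is $O(\log n)$, and the desired bound follows.
\end{proof}

The divisors in $\omega_1$ are small enough for an elementary treatment. Define
$$\omega_2(z)=4\Lambda \grS\sum_{q\le Q}\,\sideset{}{^*}\sum_{a\bmod q}A(q,a)e(az/q).$$

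\begin{lemma}\label{lemma4.2} One has $\|\omega_1-\omega_2\|_*\ll N^{1+\eps}W^{-1/2}$.
\end{lemma}

\begin{proof} For odd $d$, the congruence $\nu^2\equiv n\mmod{d}$ has $\rho(d)$ solutions. When $p\nmid 2n$ one has $\rho(p^i)=1+(n/p)$ for all $i\ge 1$. For odd $p|n$ one has $\rho(p)=1$, and $\rho(p^i)=0$ for $i\ge 2$. By Hensel's lemma and the Chinese Remainder Theorem, when $q|d$ all solutions modulo $q$ have equally many lifts modulo $d$. Let $\sigma(q,a)$ be the average of $e(-a\nu/q)$ over the solutions modulo $q$, or zero if there are none. The indicator function of the condition $d|n-z^2$ is then
$$\frac{\rho(d)}{d}\sum_{q|d}\,\sideset{}{^*}\sum_{a\bmod q}\sigma(q,a)e(az/q).$$
Consequently,
\begin{equation}\label{4.1}
\omega_1(z)=4\sum_{p\in \calP}\frac1p\sum_{(q,M)=1}B_q(Z)\sideset{}{^*}\sum_{a\bmod q}\sigma(q,a)e(az/q),
\end{equation}
where
$$B_q(Z)=\sum_{\substack{(d,M)=1\\ q|d}}\frac{\chi(d)\rho(d)}{d}w(d/Z).$$

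The quantity $B_q(Z)$ vanishes for $q>2NW^{-1/2}$. As a function of $z$, both its size and its total variation are $O(N^\eps/q)$. By partial summation and (\ref{2.4}), the terms of (\ref{4.1}) with $V<q\le 2V$ therefore have norm
$$\ll \frac{N^\eps}{V}\sup_\alpha \sum_{V<q\le 2V}\,\sideset{}{^*}\sum_{a\bmod q}\min \{ N,\|\alpha+a/q\|^{-1}\} \ll N^{2\eps}(N/V+V).$$
Thus the terms with $q>Q$ have norm $O(N^{1+\eps}(Q^{-1}+W^{-1/2}))$, which is acceptable.

Suppose now that $q\le Q$. The values of $\rho$ listed above show, for each odd prime $p$, that
$$\sum_{i\ge 0}\chi(p^i)\rho(p^i)p^{-is}=\frac{1+\chi(p)p^{-s}}{1-\psi(p)p^{-s}},$$
and that for $h\ge 1$ the terms with $i\ge h$ sum to $\chi(p^h)\rho(p^h)p^{-hs}/(1-\psi(p)p^{-s})$. Hence, when $\text{Re}(s)>1$,
$$\sum_{\substack{(d,M)=1\\ q|d}}\frac{\chi(d)\rho(d)}{d^s}=G(s)\frac{\chi(q)\rho(q)}{q^s}\prod_{p|q}\Bigl( 1+\frac{\chi(p)}{p^s}\Bigr)^{-1}.$$
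Denote the right hand side by $G_q(s)$. It is holomorphic and of polynomial growth for $\text{Re}(s)\ge \frac12$. We move the line of integration in
$$B_q(Z)=\frac1{2\pi i}\int_{(1)}\widetilde w(s)Z^sG_q(1+s)\d s$$
to $\text{Re}(s)=-\frac12$. There we use Burgess's bound $L(\frac12+it,\psi)\ll (1+|t|)n^{3/16+\eps}$ (see \cite[Theorem 12.9]{IK2004}). Since $Z\gg N/W$, this gives
$$B_q(Z)=G_q(1)+O(N^{3/8+\eps}Z^{-1/2})=G_q(1)+O(N^{-1/9}).$$
But $G_q(1)\sigma(q,a)=\grS A(q,a)$. The terms of (\ref{4.1}) with $q\le Q$ therefore sum to $\omega_2(z)+O(Q^2N^{-1/9})$, and this error has norm $O(N^{0.91})$.
\end{proof}

Put $E=\omega_0-\omega_2$. Since $W^{1/8}=N^{1/208000}$ and $1/208000>4\eta$, Lemmata \ref{lemma4.1} and \ref{lemma4.2} show that $\|E\|_*\ll N^{1-4\eta}$. By Fourier inversion,
$$\Bigl| \sum_zf(z)E(z)\Bigr| \le \|E\|_*\int_0^1|\widehat f(\theta)|\d\theta .$$
As $\omega=\omega_0$ on the support of $f$, the proof of Theorem \ref{theorem2.2} is complete.

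\section{Restricted digits}
We adopt the hypotheses of Theorem \ref{theorem1.1}, and allow implicit constants to depend on $b$. At the cost of a factor at most $b$ in $\card(\calA)$, we may suppose that $\calD_0$ consists of a single admissible digit. Call an index $i$ {\it loose} when $\card(\calD_i)\ge b-b^\eta$, and {\it tight} otherwise. There are now at most $\eta k+1$ tight indices. Put
$$\phi_i(\theta)=\frac1{\card(\calD_i)}\sum_{d\in \calD_i}e(d\theta)\quad \text{and}\quad \Phi(\theta)=\prod_{i=0}^{k-1}\phi_i(b^i\theta),$$
so that $\sum_{z\in \calA}e(\theta z)=\card(\calA)\Phi(\theta)$.

\begin{lemma}\label{lemma5.1} One has
$$\int_0^1|\Phi(\theta)|\d\theta \ll N^{3\eta-1}\quad \text{and}\quad \sum_{\substack{1<q\le 2Q\\ (q,b)=1}}q^{-3/4}\sideset{}{^*}\sum_{a\bmod q}|\Phi(a/q)|\ll k^{-1/6}.$$
\end{lemma}

\begin{proof} When $i$ is loose, one has $|\phi_i(\theta)|\le 2b^{-1}(\min \{b,\|\theta\|^{-1}\}+b^\eta)$. Provided that $b_0$ is large enough, it follows for all $\theta$ that
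$$\sum_{h=0}^{b-1}|\phi_i(\theta+h/b)|\le b^{2\eta}.$$
When $i$ is tight, this sum is at most $b$. Consider a block of indices $u\le i<u+l$, of which $t$ are tight, and write
$$T(\theta)=\prod_{u\le i<u+l}\phi_i(b^{i-u}\theta).$$
We claim that $\sum_{0\le h<b^l}|T(\theta+hb^{-l})|\le b^{2\eta l+t}$. Indeed, write $h=h'+b^{l-1}h''$ with $0\le h'<b^{l-1}$ and $0\le h''<b$. Only the factor $\phi_u$ depends on $h''$, so we may sum over $h''$ and proceed by induction on $l$. On integrating, we obtain
\begin{equation}\label{5.1}
\int_0^1|T(\theta)|\d\theta \le b^{(2\eta-1)l+t}.
\end{equation}
Since $b^k\asymp N$, the case $l=k$ gives the first estimate.

Next let $1\le V\le 2Q$, and take $l$ least with $b^l\ge 4V^2$, so that $l\le k/2$. Among $[k/l]$ disjoint blocks of length $l$, there is one with $t\le 2\eta l+1$. For this block we have $|\Phi(a/q)|\le |T(b^ua/q)|$, and multiplication by $b^u$ permutes the reduced residues modulo $q$. The reduced fractions with $q\le 2V$ are spaced at least $(2V)^{-2}$ apart. The Sobolev--Gallagher inequality therefore gives
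$$\sum_{\substack{V<q\le 2V\\ (q,b)=1}}\,\sideset{}{^*}\sum_{a\bmod q}|\Phi(a/q)|\ll \int_0^1\bigl( V^2|T(\theta)|+|T'(\theta)|\bigr) \d\theta .$$
Now $T$ is a trigonometric polynomial of degree less than $b^l$, so Bernstein's inequality in $L^1$ yields $\int_0^1|T'|\ll b^l\int_0^1|T|$. By (\ref{5.1}), the right hand side is thus $\ll b^{4\eta l}\ll V^{8\eta}$. Hence the terms with $q>k^{1/3}$ contribute $O(k^{-1/6})$ to the second sum of the lemma.

Finally, suppose that $1<q\le k^{1/3}$ and $(ab,q)=1$, so that $\|b^ia/q\|\ge 1/q$ for every $i$. When $i$ is loose, the set $\calD_i$ contains two consecutive digits, whence
$$|\phi_i(\theta)|\le 1-(2-|1+e(\theta)|)/b\le 1-8\|\theta\|^2/b.$$
At least $k/2$ indices are loose, and so $|\Phi(a/q)|\le \exp(-4k^{1/3}/b)$. These terms are therefore negligible.
\end{proof}

We can now prove Theorem \ref{theorem1.1}. Take $M=2b$, and let $f$ be the indicator function of $\calA\cap \calZ$. Every element of $\calA$ is admissible for $b$. When $b$ is even it follows that $\calA\subseteq \calZ$, and $\widehat f=\card(\calA)\Phi$. When $b$ is odd only a parity condition remains, and for a suitable sign one has
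$$\widehat f(\theta)=\tfrac12\card(\calA)\bigl( \Phi(\theta)\pm \Phi(\theta+\tfrac12)\bigr) .$$
In this case the points $a/q+\frac12$ with $(a,q)=(q,M)=1$ are distinct modulo $1$, and have reduced denominator $2q$, which is coprime to $b$. In either case, therefore, Lemma \ref{lemma5.1} and the bound $A(q,a)\ll q^{-3/4}$ show that
$$\sum_{q\le Q}\,\sideset{}{^*}\sum_{a\bmod q}A(q,a)\widehat f(a/q)=(C+O(k^{-1/6}))\card(\calA),$$
where $C=1$ or $C=\frac12$. Theorem \ref{theorem2.2} and the first estimate of Lemma \ref{lemma5.1} now give
$$\sum_{z\in \calA\cap \calZ}\omega(z)=\bigl( 4\Lambda \grS(C+O(k^{-1/6}))+O(N^{-\eta})\bigr) \card(\calA).$$
By Lemma \ref{lemma2.1} and (\ref{2.3}), the right hand side is $\gg r_3(n)N^{-1}\card(\calA)$. By (\ref{2.2}), the left hand side is $\ll R(n;\calA)$. This establishes Theorem \ref{theorem1.1}.

To deduce Corollary \ref{corollary1.2}, choose $v\ge 1$ with $b=g^v\ge b_0$, and put $k=\lceil K/v\rceil$ and $c=\eta/(2v)$. Group the base $g$ digits into blocks of length $v$. The integers in $[0,g^K)$ with the prescribed digits then form a set $\calA$ of the required shape. At most $cK+1\le \eta k$ of the sets $\calD_i$ omit any digit. Since the last base $g$ digit is free, and $g$ and $b$ have the same prime factors, the set $\calD_0$ contains an admissible digit. Thus Theorem \ref{theorem1.1} applies.

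For Corollary \ref{corollary1.3}, take $k$ largest with $b^k\le N/2$, and let each $\calD_i$ be the complement of $\calB$. When $b$ is large the quantity (\ref{1.2}) exceeds $b^\eta$, so $\calD_0$ contains an admissible digit. Theorem \ref{theorem1.1} then supplies $\gg N^{1/2}$ solutions with $x_3\in \calA$, of which only $O(N^\eps)$ have $x_3=0$.

\section{An analogue of Weyl's inequality}
It remains to prove Theorem \ref{theorem1.4} and its corollary. Take $M=2$, so that $\calZ$ is a progression with common difference $2$, and put $f(z)=e(\alpha z)$ for $z\in \calZ$. Then
$$\widehat f(\theta)\ll \min \{ N,\|2\alpha+2\theta\|^{-1}\} \quad \text{and}\quad \int_0^1|\widehat f(\theta)|\d\theta \ll \log N.$$
The points $2a/q$, with $q\le Q$ odd and $(a,q)=1$, are spaced at least $Q^{-2}$ apart modulo $1$. Choose $a/q$ among these fractions so that $\|2\alpha+2a/q\|$ is least. The other fractions contribute $O(Q^4)$ to the double sum in Theorem \ref{theorem2.2}. By Lemma \ref{lemma2.1} and (\ref{2.3}), we deduce that
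\begin{equation}\label{6.1}
\sum_{z\in \calZ}\omega(z)e(\alpha z)=4\Lambda \grS\bigl( A(q,a)\widehat f(a/q)+O(N^{1-3\eta})\bigr) .
\end{equation}
When $\alpha=0$ one has $q=1$, and so the total mass of $\omega$ is $\asymp \Lambda \grS N\asymp r_3(n)$. Let $\mu$ be $\omega$ divided by its total mass, extended by zero outside $\calZ$. The required upper bound for $\mu(z)$ follows from (\ref{2.2}). For general $\alpha$, we have
$$A(q,a)\widehat f(a/q)\ll \frac{Nq^\eps}{q+Nq\|2\alpha+2a/q\|}\le \frac{Nq^\eps}{q+N\|2q\alpha\|},$$
and Theorem \ref{theorem1.4} follows from (\ref{6.1}).

Finally, suppose that $\alpha$ is algebraic and irrational. When $1\le h,q\le Q$, Roth's theorem gives $\|2qh\alpha\|\gg Q^{-4}$. Theorem \ref{theorem1.4} therefore shows that
$$\sum_z\mu(z)e(h\alpha z)\ll N^{-3\eta}\quad (1\le h\le Q).$$
By the Erd\H os--Tur\'an inequality, the set of $z$ with $\|\alpha z-\beta\|<N^{-2\eta}$ has $\mu$-measure $2N^{-2\eta}+O(N^{-3\eta}\log N)$. This is positive for large $n$. Every $z$ in the support of $\mu$ occurs as $x_3$ in a solution of (\ref{1.1}), and so Corollary \ref{corollary1.5} is proved.

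\begin{thebibliography}{99}
\bibitem{BB2005} V. Blomer and J. Br\"udern, \emph{A three squares theorem with almost primes}, Bull. London Math. Soc. \textbf{37} (2005), 507--513.

\bibitem{BBD2009} V. Blomer, J. Br\"udern and R. Dietmann, \emph{Sums of smooth squares}, Compos. Math. \textbf{145} (2009), 1401--1441.

\bibitem{Bou2015} J. Bourgain, \emph{Prescribing the binary digits of primes, II}, Israel J. Math. \textbf{206} (2015), 165--182.

\bibitem{DM2000} C. Dartyge and C. Mauduit, \emph{Nombres presque premiers dont l'\'ecriture en base $r$ ne comporte pas certains chiffres}, J. Number Theory \textbf{81} (2000), 270--291.

\bibitem{Duk1988} W. Duke, \emph{Hyperbolic distribution problems and half-integral weight Maass forms}, Invent. Math. \textbf{92} (1988), 73--90.

\bibitem{DFI1995} W. Duke, J. B. Friedlander and H. Iwaniec, \emph{Equidistribution of roots of a quadratic congruence to prime moduli}, Ann. of Math. (2) \textbf{141} (1995), 423--441.

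\bibitem{DFI2012} W. Duke, J. B. Friedlander and H. Iwaniec, \emph{Weyl sums for quadratic roots}, Int. Math. Res. Not. (2012), no. 11, 2493--2549; erratum, 2646--2648.

\bibitem{GF1990} E. P. Golubeva and O. M. Fomenko, \emph{A remark on the asymptotic distribution of integer points on a large three-dimensional sphere}, Zap. Nauchn. Sem. LOMI \textbf{185} (1990).

\bibitem{Gre2025} B. Green, \emph{Waring's problem with restricted digits}, Compos. Math. \textbf{161} (2025).

\bibitem{Hoo1963} C. Hooley, \emph{On the number of divisors of quadratic polynomials}, Acta Math. \textbf{110} (1963), 97--114.

\bibitem{HR2022} P. Humphries and M. Radziwi\l\l, \emph{Optimal small scale equidistribution of lattice points on the sphere, Heegner points, and closed geodesics}, Comm. Pure Appl. Math. \textbf{75} (2022), 1936--1996.

\bibitem{Iwa1978} H. Iwaniec, \emph{Almost-primes represented by quadratic polynomials}, Invent. Math. \textbf{47} (1978), 171--188.

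\bibitem{Iwa1987} H. Iwaniec, \emph{Fourier coefficients of modular forms of half-integral weight}, Invent. Math. \textbf{87} (1987), 385--401.

\bibitem{IK2004} H. Iwaniec and E. Kowalski, \emph{Analytic number theory}, American Mathematical Society, Providence, RI, 2004.

\bibitem{Lin1968} Yu. V. Linnik, \emph{Ergodic properties of algebraic fields}, Springer, New York, 1968.

\bibitem{Mag2007} \'A. Magyar, \emph{On the distribution of lattice points on spheres and level surfaces of polynomials}, J. Number Theory \textbf{122} (2007), 69--83.

\bibitem{May2019} J. Maynard, \emph{Primes with restricted digits}, Invent. Math. \textbf{217} (2019), 127--218.

\bibitem{OAI2026} OpenAI, \emph{The quasi-Riemann hypothesis: a zero-free half-plane $\Re s>7/8$}, preprint, 30 September 2026, github.com/openai/math.

\bibitem{SZ2026} Y.-C. Sun and L. Zhao, \emph{The optimal scale in Linnik's microsquare problem for almost all integers}, arXiv:2609.13894.

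\bibitem{Woo2014} T. D. Wooley, \emph{On Linnik's conjecture: sums of squares and microsquares}, Int. Math. Res. Not. (2014), no. 20, 5713--5736.
\end{thebibliography}
\end{document}
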